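\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\w}{\omega}
\newcommand{\II}{\mathbb I}
\newcommand{\IR}{\mathbb R}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\HH}{\mathcal H}
\newcommand{\BA}{\mathsf{BA}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\mesh}{\mathrm{mesh}}
\newcommand{\nonM}{\mathrm{non}(\mathcal M)}
\newcommand{\bb}{\mathfrak b}
\newcommand{\cc}{\mathfrak c}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q_0}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{problem}{Problem}

\title[Uncountable dense subsets of manifolds]{Uncountable dense subsets of manifolds and the Stepr\=ans--Watson conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
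\keywords{Baumgartner's axiom, $\kappa$-dense set, $Q$-set, absorptive set, tame ball, $n$-manifold, Hilbert cube manifold}
\subjclass[2020]{03E17, 54A35, 54H05, 57N20}

\begin{document}
\begin{abstract}
Let $X$ be a separable manifold without boundary of dimension at least two, a separable Hilbert cube manifold, the Cantor cube, or the Baire space. We prove that all $\w_1$-dense subsets of $X$ are ambiently homeomorphic if and only if every set of reals of cardinality $\w_1$ is a $Q$-set, and that this condition follows from Baumgartner's axiom. This confirms a conjecture made by Stepr\=ans and Watson in 1987. More generally, the least uncountable $\kappa$ for which $X$ has two inequivalent $\kappa$-dense subsets is the least cardinality $\qq$ of a set of reals that is not a $Q$-set.
\end{abstract}
\maketitle

The aim of this paper is to determine when the $\w_1$-dense subsets of a manifold are unique up to a homeomorphism of the manifold.

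All spaces below are separable and metrizable, and $\kappa$ denotes a cardinal with $\w_1\le\kappa\le\cc$. A subset $A$ of a space $X$ is {\em $\kappa$-dense} if $|A\cap U|=\kappa$ for every non-empty open set $U\subset X$. We write $\BA_\kappa(X)$ for the statement that any two $\kappa$-dense sets $A,B\subset X$ are {\em ambiently homeomorphic}, that is, $h(A)=B$ for some homeomorphism $h:X\to X$.

For countable dense subsets of Euclidean spaces and of the Hilbert cube, the corresponding uniqueness is classical and is due to Cantor, Fr\'echet, Brouwer and Fort (see \cite{HvM}). For uncountable sets the answer depends on the axioms of set theory. The statement $\BA_{\w_1}(\IR)$ is equivalent to {\em Baumgartner's axiom} $\BA$, which says that all $\w_1$-dense sets of reals are order isomorphic. Baumgartner \cite{Baum} proved that $\BA$ is consistent, and Abraham and Shelah \cite{AS} proved that it does not follow from $\mathsf{MA}+\neg\mathsf{CH}$. Other spaces behave differently. If $\kappa$ is less than the pseudointersection number $\pp$, then $\BA_\kappa(X)$ holds for Euclidean spaces and closed manifolds of dimension $\ge2$ by Stepr\=ans and Watson \cite{SW}, and for the Cantor cube $2^\w$ and the Baire space $\w^\w$ by Baldwin and Beaudoin \cite{BB}. Thus $\BA_{\w_1}(\IR^2)$ does not imply $\BA$. The opposite implication was conjectured in \cite{SW}.

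\begin{conjecture}[Stepr\=ans--Watson]\label{conj}
$\BA$ implies $\BA_{\w_1}(\IR^n)$ for every finite $n\ge2$.
\end{conjecture}

It is known that $\BA$ implies $2^{\w_1}=\cc$ (Abraham, Rubin and Shelah \cite{ARS}) and $\bb>\w_1$ (Todor\v cevi\'c \cite{Tod}). The approach to Conjecture~\ref{conj} suggested in \cite{SW} was to strengthen the second conclusion to $\pp>\w_1$. The work closest to ours is that of Switzer \cite{Sw1}, \cite{Sw2}, where the conjecture is recorded as open. In \cite{Sw2} he shows that the usual ways of forcing $\BA$ or $\BA_{\w_1}(2^\w)$ also force $\pp>\w_1$. In \cite{Sw1} he studies a weak axiom proposed by Medini. A non-empty space is {\em $\kappa$-crowded} if it is $\kappa$-dense in itself, and the axiom $\BA^-_\kappa$ says that all $\kappa$-crowded spaces are homeomorphic. By results of Switzer and Medini \cite[\S3]{Sw1}, already $\BA^-_{\w_1}$ implies $2^{\w_1}=\cc$ and $\bb>\w_1$. Whether it implies $\BA_{\w_1}(2^\w)$ or $\BA_{\w_1}(\w^\w)$ is left open in \cite{Sw1}.

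We shall prove Conjecture~\ref{conj} by showing that these statements are governed by a cardinal other than $\pp$. A set $Z\subset\IR$ is a {\em $Q$-set} if each of its subsets is an $F_\sigma$-set in $Z$, and $\qq$ is the least cardinality of a subset of $\IR$ that is not a $Q$-set. Recall that $\bb$ is the least cardinality of a subset of $\w^\w$ lying in no $\sigma$-compact set, and $\nonM$ is the least cardinality of a non-meager subset of a perfect Polish space. We have
$$\w_1\le\pp\le\qq\le\bb\le\nonM\le\cc,$$
see \cite[Theorem 2]{BMZ} and \cite{Blass}. Dow \cite{Dow} proved that $\w_1=\pp<\qq$ is consistent (see also \cite{Bre} and \cite[Theorem 4]{BMZ}).

By a {\em manifold} we mean a non-empty space that is locally homeomorphic either to $\IR^n$ for a fixed finite $n\ge2$, or to open subsets of the Hilbert cube $\II^\w$, where $\II=[0,1]$. A space is called {\em admissible} if it is a manifold, the Cantor cube, or the Baire space. Our main result, Theorem~\ref{t:char}, says that for every admissible $X$ both $\BA_\kappa(X)$ and $\BA^-_\kappa$ fail for the first time at $\kappa=\qq$.

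The method comes from the paper of Banakh and Repov\v s \cite{BR} on universal meager $F_\sigma$-sets. They build ambient homeomorphisms by successive corrections inside vanishing families of disjoint tame balls. They use these to show that a universal meager $F_\sigma$-set is absorptive, and hence unique by the theorem of West \cite{West} and Geoghegan and Summerhill \cite{GS}. A set of cardinality $\w_1<\cc$ is not an $F_\sigma$-set, so that theorem does not apply to it. We shall instead absorb compact sets {\em together with their traces} on the given set.
\smallskip

Let us fix the terminology. Let $X$ be an admissible space with a compatible complete metric $d$. For an open set $V\subset X$ let $\HH(V)$ be the group of homeomorphisms of $X$ that are the identity outside $V$. The supremum of the diameters of the members of a family $\W$ is denoted by $\mesh(\W)$. For homeomorphisms $f,g$ of $X$ put
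$$\hat d(f,g)=\sup_{x\in X}\max\{d(f(x),g(x)),\,d(f^{-1}(x),g^{-1}(x))\}.$$
If $\sum_n\hat d(h_{n+1},h_n)<\infty$, then the sequences $(h_n)$ and $(h_n^{-1})$ converge uniformly to mutually inverse homeomorphisms.

As in \cite{BR}, a {\em tame open ball} in a manifold $X$ is the interior of a compact set $D$ having an open neighborhood $O$ such that the pair $(O,D)$ is homeomorphic to $(\IR^n,\II^n)$ or, in the infinite-dimensional case, to $(\II^\w\times[0,\infty),\II^\w\times[0,1])$. In $2^\w$ and $\w^\w$ we give this name to every non-empty clopen set. In all cases tame open balls form a base of the topology (for Hilbert cube manifolds see \cite[12.2]{Chap}).

A {\em tame compactum} in $X$ is a nowhere dense compact set which, for every $\varepsilon>0$, is covered by finitely many tame open balls of diameter $<\varepsilon$ with pairwise disjoint closures. This is a compact counterpart of the tame $G_\delta$-sets of \cite{BR}. By compactness, the definition does not depend on the metric, so homeomorphisms of $X$ preserve tame compacta. Tame compacta are zero-dimensional, and their closed subsets are tame. A subset of $X$ is {\em $\sigma$-tame} if it is covered by countably many tame compacta.

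The next proposition is the only place where dimension one has to be excluded.

\begin{proposition}\label{p:move}
Let $V$ be a tame open ball in an admissible space $X$, and let a tame compactum $K\subset V$ be partitioned into closed sets $K_1,\dots,K_m$. For any non-empty open sets $W_1,\dots,W_m\subset V$ there is $g\in\HH(V)$ such that $g(K_i)\subset W_i$ for all $i\le m$.
\end{proposition}

\begin{proof}
Suppose first that $X$ is $2^\w$ or $\w^\w$. As $K$ is nowhere dense, there are disjoint non-empty clopen sets $B_i\supset K_i$ whose union is a proper subset of $V$. There are also disjoint non-empty clopen sets $B_i'\subset W_i$ whose union is a proper subset of $V$. All non-empty clopen subsets of $X$ are homeomorphic, so some $g\in\HH(V)$ maps each $B_i$ onto $B_i'$.

Now let $X$ be a manifold. Cover $K$ by tame open balls $B_1,\dots,B_r$ whose closures are disjoint and lie in $V$, and such that each $B_l$ meets exactly one piece $K_{i(l)}$. Enlarge the sets $\bar B_l$ to disjoint compact neighborhoods $D_l\subset V$, each of which is a cone over its boundary. In finite dimensions a slightly larger cube will do. In the infinite-dimensional case take $\II^\w\times[0,t]$ with $t>1$ close to $1$. This is a cone with base $\II^\w\times\{t\}$, because the cone over $\II^\w$ is a Hilbert cube \cite[12.2]{Chap} and homeomorphisms between $Z$-sets of Hilbert cubes extend to the whole cubes \cite[11.1]{Chap}. Let $c_l$ be the vertex of $D_l$.

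Manifolds are strongly locally homogeneous, so $\HH(O)$ acts transitively on each connected open set $O$. Since no finite set separates $V$, we can move the vertices one at a time and obtain $f\in\HH(V)$ with $f(c_l)\in W_{i(l)}$ for all $l$. Pushing along the rays of the cones $D_l$, we find $s\in\HH(V)$ with $s(\bar B_l)\subset f^{-1}(W_{i(l)})$ for all $l$. Then $g=f\circ s$ is as required.
\end{proof}

The following extension property is essentially classical: compare the Knaster--Reichbach theorem \cite{KR}, the unknotting of $Z$-sets, and the equivalence of tame Cantor sets in $\IR^n$. We give one proof for all cases, following the scheme of \cite[Theorem 3]{BR}.

\begin{proposition}\label{p:ext}
Let $V$ be a tame open ball in an admissible space $X$. Every homeomorphism $f:K\to L$ between tame compacta $K,L\subset V$ extends to a homeomorphism $h\in\HH(V)$.
\end{proposition}

\begin{proof}
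Call a pair $(h,\W)$ an {\em approximation} of $f$ if $h\in\HH(V)$, $\W$ is a finite disjoint family of tame open balls in $V$ covering $K$, and $f(K\cap W)\subset h(W)$ for all $W\in\W$. In this case $f(K\cap W)=L\cap h(W)$, so the {\em inverse} pair $(h^{-1},h(\W))$ is an approximation of $f^{-1}$. We say that an approximation $(h',\W')$ {\em improves} $(h,\W)$ if $\W'$ refines $\W$, $h'(W)=h(W)$ for all $W\in\W$, and $h'=h$ outside $\bigcup\W$. This relation is transitive and is preserved by passing to inverse pairs.

Let $(h,\W)$ be an approximation and let $\varepsilon>0$. Cover $L$ by a finite disjoint family $\V$ of tame open balls that refines $h(\W)$ and has mesh $<\varepsilon$. For $W\in\W$, the tame compactum $h(K\cap W)$ is partitioned into the closed sets $h(f^{-1}(L\cap U))$, where $U\in\V$ and $U\subset h(W)$. Apply Proposition~\ref{p:move} in each ball $h(W)$ and compose the resulting homeomorphisms. We get a homeomorphism $g$ such that $g(h(f^{-1}(L\cap U)))\subset U$ for all $U\in\V$. Put $h'=g\circ h$ and $\W'=(h')^{-1}(\V)$. Then $(h',\W')$ is an approximation improving $(h,\W)$, and $\mesh(h'(\W'))<\varepsilon$. The same argument applied to the inverse pair gives a further improvement $(h'',\W'')$ with $\mesh(\W'')<\varepsilon$. Since $h''(\W'')$ refines $h'(\W')$, its mesh is also $<\varepsilon$.

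Starting from $(\id,\{V\})$, we thus obtain successive improvements $(h_n,\W_n)$, $n\ge1$, such that $\W_n$ and $h_n(\W_n)$ have mesh $<2^{-n}$. Then $\hat d(h_{n+1},h_n)\le2^{-n}$, and $d(h_n(x),f(x))\le2^{-n}$ for $x\in K$. Hence $h=\lim_n h_n$ belongs to $\HH(V)$ and extends $f$.
\end{proof}

Next we check that tame compacta are plentiful.

\begin{proposition}\label{p:cover}
Let $X$ be an admissible space.
\begin{enumerate}
\item Every set $A\subset X$ with $|A|<\bb$ is $\sigma$-tame. If $X$ is a manifold or the Cantor cube, then $|A|<\nonM$ suffices.
\item If $B\subset X$ is $\kappa$-dense and $\sigma$-tame, then each non-empty open set $U\subset X$ contains a tame compactum $P$ with $|B\cap P|=\kappa$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. For $\w^\w$ and $2^\w$ this follows from the definitions of $\bb$ and $\nonM$. A manifold has a countable cover by $\sigma$-compact charts, and a compact subset of an open set is tame in that set if and only if it is tame in the whole manifold. So we may assume that $X$ is $\IR^n$ or $\II^\w$, and that $|A|<\nonM$.

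If $X=\IR^n$, then the projections of $A$ to the axes are meager. Hence $A$ is covered by countably many products of $n$ nowhere dense compact subsets of $\IR$. Such a product is tame, being covered by finitely many small open boxes with disjoint closures.

If $X=\II^\w$, we use Theorem 1.5(2) of \cite{BMRZ}: every subset of $\II^\w$ of cardinality $<\nonM$ is covered by countably many {\em minimal} Cantor sets. These are the Cantor sets that can be mapped into any given Cantor subset of $\II^\w$ by a homeomorphism of $\II^\w$. A dyadic system of tame open balls produces a tame Cantor set, so minimal Cantor sets are tame.
\smallskip

2. Each non-empty open set $O$ is an $F_\sigma$-set, so $B\cap O$ is covered by countably many tame compacta lying in $O$. The cardinalities of their intersections with $B$ have supremum $\kappa$. If $\kappa$ has uncountable cofinality, then the supremum is attained and we take $O=U$.

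Otherwise write $\kappa=\sup_{i\in\w}\kappa_i$ with $\kappa_i<\kappa$. Choose a point $x\in U$ and tame open balls $N_i\subset U$ around $x$ such that $\bar N_{i+1}\subsetneq N_i$ and $\diam(N_i)\to0$. Choose tame compacta $P_i\subset N_i\setminus\bar N_{i+1}$ with $|B\cap P_i|\ge\kappa_i$. The set $P=\{x\}\cup\bigcup_iP_i$ is compact and nowhere dense, and $|B\cap P|=\kappa$. For each $k$ it lies in $N_k\cup P_0\cup\dots\cup P_{k-1}$, and the sets $\bar N_k,P_0,\dots,P_{k-1}$ are pairwise disjoint. Therefore $P$ is tame.
\end{proof}

We can now define absorption for arbitrary sets $A,B\subset X$. A topological embedding $e:K\to X$ of a set $K\subset X$ is {\em $(A,B)$-exact} if $e^{-1}(B)=K\cap A$. Restrictions of exact embeddings are exact. We say that $B$ {\em absorbs} $A$ if $A$ is covered by tame compacta $K_n$, $n\in\w$, such that for every $n$ and every non-empty open set $U\subset X$ there is an $(A,B)$-exact embedding of $K_n$ onto a tame compactum in $U$.

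\begin{theorem}[Uniqueness Theorem for Mutually Absorbing Sets]\label{t:unique}
Suppose that subsets $A,B$ of an admissible space $X$ absorb each other. Then for every compatible complete metric $d$ and every $\delta>0$ there is a homeomorphism $h:X\to X$ such that $h(A)=B$ and $\hat d(h,\id)\le\delta$.
\end{theorem}

\begin{proof}
Let the tame compacta $K_n$ witness that $B$ absorbs $A$, and let the tame compacta $L_n$ witness that $A$ absorbs $B$. Starting with $h_0=\id$ and $C_0=\emptyset$, we shall construct homeomorphisms $h_n$ of $X$ and compact sets $C_n\subset X$ such that for all $n\in\w$:
\begin{enumerate}
\item $h_n|C_n$ is $(A,B)$-exact;
\item $C_n\subset C_{n+1}$ and $h_{n+1}|C_n=h_n|C_n$;
\item $K_n\subset C_{2n+1}$ and $L_n\subset h_{2n+2}(C_{2n+2})$;
\item $\hat d(h_{n+1},h_n)\le2^{-n-1}\delta$.
\end{enumerate}

Suppose that $f=h_{2n}$ and $C=C_{2n}$ are given, and put $K=K_n$ and $\varepsilon=2^{-2n-1}\delta$. Since $K$ is zero-dimensional, $K\setminus C$ is the union of an at most countable disjoint family of non-empty clopen subsets $Z_0,Z_1,\dots$ of $K$. With the convention $d(x,\emptyset)=\infty$, the open sets
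$$O_i=\{x\in X\setminus C:d(x,Z_i)<d(x,K\setminus Z_i)\}$$
are pairwise disjoint and satisfy $O_i\cap K=Z_i$. Cover the tame compactum $Z_i$ by a finite disjoint family $\W_i$ of tame open balls in $O_i$, so small that both $\W_i$ and $f(\W_i)$ have mesh $<2^{-i}\varepsilon$. Put $\W=\bigcup_i\W_i$.

For each $W\in\W$ choose an $(A,B)$-exact embedding $e_W:K\to f(W)$ with tame image. The set $K\cap W$ is compact, and $f^{-1}\circ e_W$ maps it homeomorphically onto a tame compactum in $W$. By Proposition~\ref{p:ext}, there is $g_W\in\HH(W)$ such that $f\circ g_W=e_W$ on $K\cap W$. Let $g$ be the bijection of $X$ that equals $g_W$ on each $W\in\W$ and is the identity elsewhere. Since $\mesh(\W_i)<2^{-i}\varepsilon$, both $g$ and $g^{-1}$ are uniform limits of finite compositions of the maps $g_W^{\pm1}$. So $g$ is a homeomorphism.

Put $h_{2n+1}=f\circ g$ and $C_{2n+1}=C\cup K$. The map $h_{2n+1}$ agrees with $f$ on $C$ and with $e_W$ on each $K\cap W$, so it is $(A,B)$-exact on $C_{2n+1}$. Moreover,
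$$\hat d(h_{2n+1},f)\le\max\{\mesh(f(\W)),\mesh(\W)\}\le\varepsilon.$$

The inverse $h_{2n+1}^{-1}$ is $(B,A)$-exact on the compact set $C'=h_{2n+1}(C_{2n+1})$. Repeat the argument with $A$ and $B$ interchanged and with $h_{2n+1}^{-1},C',L_n,\varepsilon/2$ in place of $f,C,K,\varepsilon$. Let $h_{2n+2}$ be the inverse of the resulting homeomorphism and put $C_{2n+2}=h_{2n+2}^{-1}(C'\cup L_n)$. This completes the inductive step.

By (4), the limit $h=\lim_nh_n$ is a homeomorphism with $\hat d(h,\id)\le\delta$. By (1) and (2), it is $(A,B)$-exact on $\bigcup_nC_n$. By (2) and (3), this union contains both $A$ and $h^{-1}(B)$. Hence $h(A)=B$.
\end{proof}

To produce exact embeddings we need three standard facts.
\begin{itemize}
\item[(F1)] A space of cardinality $<\cc$ is zero-dimensional and so embeds in $2^\w$ and in $\IR$.
\item[(F2)] A Borel map from an arbitrary subspace of a space $X$ to a non-empty Polish space extends to a Borel map on $X$ (Kuratowski, see \cite[12.2]{Ke}).
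\item[(F3)] If $E$ is a Borel subset of a Polish space and $S\subset E$ has cardinality $<\bb$, then $S$ lies in a $\sigma$-compact subset of $E$.
\end{itemize}
To see (F3) for non-empty $E$, take a continuous surjection $\w^\w\to E$, choose one preimage of each point of $S$, and apply the definition of $\bb$.

\begin{theorem}[Uniqueness Theorem for $\kappa$-Dense Sets]\label{t:dense}
If $\kappa<\qq$, then $\BA_\kappa(X)$ holds for every admissible space $X$.
\end{theorem}

\begin{proof}
Let $A,B$ be $\kappa$-dense in $X$. By symmetry and Theorem~\ref{t:unique}, it suffices to show that $B$ absorbs $A$. Fix a base $\{U_j\}_{j\in\w}$ of non-empty open sets. Since $\kappa<\qq\le\bb$, Proposition~\ref{p:cover} shows that $A$ and $B$ are $\sigma$-tame and provides tame compacta $P_j\subset U_j$ with $|B\cap P_j|=\kappa$.

Choose arbitrary bijections $f_j:A\to B\cap P_j$. By (F1) and the inequality $\kappa<\qq$, all subsets of the spaces $A$ and $B\cap P_j$ are relatively Borel. So $f_j$ and $f_j^{-1}$ are Borel maps, and by (F2) they extend to Borel maps $\varphi_j:X\to P_j$ and $\psi_j:P_j\to X$. The Borel set
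$$E=\{x\in X:\psi_j(\varphi_j(x))=x\mbox{ for all }j\in\w\}$$
contains $A$, and each $\varphi_j$ is injective on $E$. If $x\in E$ and $\varphi_j(x)\in B$, then $x=\psi_j(\varphi_j(x))=f_j^{-1}(\varphi_j(x))\in A$. Thus $E\cap\varphi_j^{-1}(B)=A$.

The graph $\Gamma$ of the map $\varphi=(\varphi_j)_{j\in\w}:E\to\prod_jP_j$ is a Borel subset of $X\times\prod_jP_j$. By (F3), the set $\{(x,\varphi(x)):x\in A\}$ is covered by countably many compact subsets of $\Gamma$. Their projections to $X$ are compact subsets of $E$ covering $A$. On each of them $\varphi$ has compact graph and is therefore continuous. Intersecting these sets with countably many tame compacta that cover $A$, we obtain tame compacta $K_n\subset E$, $n\in\w$, which cover $A$ and on which all maps $\varphi_j$ are continuous. For all $n$ and $j$, the map $\varphi_j|K_n$ is an $(A,B)$-exact embedding onto a closed, hence tame, subset of $P_j\subset U_j$.
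\end{proof}

We turn to the converse. The first part of the next proposition is contained in \cite[Lemma 2.6]{Sw1}, and the failure of $\BA^-_\bb$ is due to Medini (see \cite[\S3]{Sw1}). We include the proofs.

\begin{proposition}\label{p:weak}
\begin{enumerate}
\item If $\BA_\kappa(Y)$ holds for some non-empty perfect Polish space $Y$, then $\BA^-_\kappa$ holds.
\item Assume $\BA^-_\kappa$, where $\kappa$ has uncountable cofinality. Then for every subset $S$ of cardinality $\kappa$ of a Polish space $G$ there is a compact set $D\subset G$ with $|S\cap D|=\kappa$.
\item $\BA^-_\bb$ is false.
\end{enumerate}
\end{proposition}

\begin{proof}
1. The set $Y$ and the complement of a point are $\cc$-dense and are not ambiently homeomorphic, so $\kappa<\cc$. By (F1), a $\kappa$-crowded space $Z$ embeds in $2^\w$. Its closure is a Cantor set, in which the complement of $Z$ is dense. Removing a countable dense subset of this complement, we see that $Z$ embeds densely in $\w^\w$. The space $Y$ contains a dense copy of $\w^\w$, so $Z$ is homeomorphic to a $\kappa$-dense subset of $Y$. All such subsets are homeomorphic by $\BA_\kappa(Y)$.
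\smallskip

2. Let $N$ be a countable dense subset of $2^\w$. The space $G$ is a continuous image of $2^\w\setminus N\cong\w^\w$. After choosing one preimage of each point of $S$, we may assume that $G=2^\w\setminus N$. Let $P$ be the closed set of points of $2^\w$ all of whose neighborhoods contain $\kappa$ points of $S$. The assumption on the cofinality gives $|S\setminus P|<\kappa$, so the space $Z=(S\cup N)\cap P$ is $\kappa$-crowded. By $\BA_\kappa^-$, it is homeomorphic to $Z\times Z$. Every countable subset of $Z\times Z$ misses some closed set of the form $Z\times\{z\}$. Hence $Z$ has a closed subset $F$ of cardinality $\kappa$ that misses $N$. The closure $D$ of $F$ in $P$ also misses $N$, because $N\cap P\subset Z$. So $D$ is a compact subset of $G$ with $F\subset S\cap D$.
\smallskip

3. The cardinal $\bb$ is regular, and $\w^\w$ contains an unbounded set that is well-ordered in type $\bb$ by eventual dominance \cite{Blass}. A compact set contains fewer than $\bb$ of its points. Now apply part 2.
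\end{proof}

The next proof uses a non-increasing sequence of ordinals in the manner of Devlin and Shelah's proof of the weak diamond principle \cite{DS}.

\begin{theorem}\label{t:fail}
$\BA^-_{\qq}$ is false.
\end{theorem}

\begin{proof}
Put $\kappa=\qq$ and assume $\BA^-_\kappa$. Since $\qq\le\bb$, Proposition~\ref{p:weak}(3) gives $\kappa<\bb$. Take a set $Z_0\subset\IR$ of cardinality $\kappa$ that is not a $Q$-set. The larger set $Z=Z_0+\IQ$ is $\kappa$-crowded and is not a $Q$-set either. Fix a set $S\subset Z$ that is not an $F_\sigma$-set in $Z$.

We first show that for every space $Y$ of cardinality $\kappa$ there is a Borel map $Z\to Y$ with countable fibers. Let $N$ be a countable dense subset of $Y$. Let $Y'\subset Y^\w$ consist of all sequences
$$(y_0,\dots,y_{k-1},y,y,y,\dots)\quad\mbox{with $k\in\w$, $y_0,\dots,y_{k-1}\in N$ and $y\in Y$.}$$
The set $Y'$ is $\kappa$-dense in $Y^\w$, so it is homeomorphic to $Z$ by $\BA^-_\kappa$. The map $\lim:Y'\to Y$ has countable fibers, and it is Borel as the pointwise limit of the coordinate projections. This gives the desired map.

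Fix an injective enumeration $Z=\{z_\xi:\xi<\kappa\}$. Fix also an $F_\sigma$-set $F\subset2^\w\times\IR$ such that every $F_\sigma$-subset of $\IR$ is a section $F_t=\{x:(t,x)\in F\}$, see \cite[22.3]{Ke}. By induction on $n\in\w$ we shall define functions $r_n,\rho_n:Z\to\kappa$ with countable fibers and Borel subsets $S_n$ of $Z$. Put $r_0(z_\xi)=\xi$.

Suppose that $r_n$ is given. For each $\xi<\kappa$ the set $M_{n,\xi}=\{z\in Z:r_n(z)\le\xi\}$ has cardinality $<\qq$, so it is a $Q$-set. Choose $t_{n,\xi}\in2^\w$ such that
\begin{equation}\label{eq:code}
F_{t_{n,\xi}}\cap M_{n,\xi}=S\cap M_{n,\xi}.\tag{$*$}
\end{equation}
The subspace $Y_n=\{(z_\xi,t_{n,\xi}):\xi<\kappa\}$ of $\IR\times2^\w$ has cardinality $\kappa$. Hence there is a Borel map $g_n:Z\to Y_n$ with countable fibers. Define $\rho_n$ by
$$g_n(z)=(z_{\rho_n(z)},t_{n,\rho_n(z)}).$$
Then $\rho_n$ has countable fibers and the map $z\mapsto t_{n,\rho_n(z)}$ is Borel. So the set
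$$S_n=\{z\in Z:(t_{n,\rho_n(z)},z)\in F\}$$
is Borel in $Z$. Finally put $r_{n+1}=\min\{r_n,\rho_n\}$. This function again has countable fibers.

For each $z\in Z$ the ordinals $r_n(z)$ form a non-increasing sequence, which must be eventually constant. Thus for all sufficiently large $n$ we have $r_n(z)\le\rho_n(z)$, that is, $z\in M_{n,\rho_n(z)}$. For these $n$, equality~\eqref{eq:code} shows that $z\in S_n$ if and only if $z\in S$. Consequently,
$$S=\bigcup_{m\in\w}\bigcap_{n\ge m}S_n,$$
and so $S=E\cap Z$ for a Borel set $E\subset\IR$. Since $\kappa<\bb$, fact (F3) gives a $\sigma$-compact set $H$ with $S\subset H\subset E$. Then $S=H\cap Z$ is an $F_\sigma$-set in $Z$, which is a contradiction.
\end{proof}

Putting these results together, we obtain the main theorem.

\begin{theorem}[Characterization of Baumgartner Axioms for Admissible Spaces]\label{t:char}
For an admissible space $X$ and a cardinal $\w_1\le\kappa\le\cc$ the following conditions are equivalent:
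\begin{enumerate}
\item $\BA_\lambda(X)$ holds for every uncountable cardinal $\lambda\le\kappa$;
\item $\BA^-_\lambda$ holds for every uncountable cardinal $\lambda\le\kappa$;
\item $\kappa<\qq$.
\end{enumerate}
In particular, each of the statements $\BA_{\w_1}(X)$ and $\BA^-_{\w_1}$ is equivalent to $\qq>\w_1$.
\end{theorem}

\begin{proof}
The implication $(1)\Rightarrow(2)$ is Proposition~\ref{p:weak}(1). If $\kappa\ge\qq$, then (2) fails at $\lambda=\qq$ by Theorem~\ref{t:fail}, which proves $(2)\Rightarrow(3)$. The implication $(3)\Rightarrow(1)$ is Theorem~\ref{t:dense}.
\end{proof}

For $X=2^\w$ and $X=\w^\w$ this answers the question from \cite{Sw1} mentioned above. It also yields Conjecture~\ref{conj}.

\begin{corollary}
Assume $\BA$. Then every set of reals of cardinality $\w_1$ is a $Q$-set, and $\BA_{\w_1}(X)$ holds for every admissible space $X$. In particular, $\BA_{\w_1}(\IR^n)$ holds for all finite $n\ge2$.
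\end{corollary}

\begin{proof}
An order isomorphism between dense subsets of $\IR$ extends to a homeomorphism of $\IR$, so $\BA$ gives $\BA_{\w_1}(\IR)$. Then $\BA^-_{\w_1}$ holds by Proposition~\ref{p:weak}(1), and Theorem~\ref{t:char} applies with $\kappa=\w_1$.
\end{proof}

Applying Theorem~\ref{t:char} in Dow's model of $\w_1=\pp<\qq$, we see that the sufficient condition of \cite{SW} and \cite{BB} is not necessary.

\begin{corollary}
It is consistent with ZFC that $\pp=\w_1$ and $\BA_{\w_1}(X)$ holds for every admissible space $X$.
\end{corollary}

Theorem~\ref{t:char} does not decide $\BA_\kappa(X)$ for an individual cardinal $\kappa>\qq$. Nevertheless, Theorem~\ref{t:unique} lets us prove the analogue of Conjecture~\ref{conj} for every cardinal of uncountable cofinality, with any perfect Polish space in place of the line.

\begin{theorem}[Transfer Theorem]\label{t:transfer}
Let $\kappa\le\cc$ have uncountable cofinality, and suppose that $\BA_\kappa(Y)$ holds for some non-empty perfect Polish space $Y$. Then $\BA_\kappa(X)$ holds whenever $X$ is a manifold or the Cantor cube.
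\end{theorem}

\begin{proof}
Choose pairwise disjoint nowhere dense Cantor sets $C_n\subset Y$, $n\in\w$, such that every non-empty open subset of $Y$ contains some $C_n$ with $n\ge1$. Their union contains a $\kappa$-dense set, so $\BA_\kappa(Y)$ implies that all $\kappa$-dense subsets of $Y$ are meager. Every subset of $Y$ of cardinality $\le\kappa$ lies in a $\kappa$-dense set, and hence $\kappa<\nonM$. Moreover, $\BA^-_\kappa$ holds by Proposition~\ref{p:weak}(1).

Let $A,B$ be $\kappa$-dense in $X$. Again it suffices to show that $B$ absorbs $A$. Fix a base $\{U_j\}_{j\in\w}$ of non-empty open subsets of $X$. By Proposition~\ref{p:cover}, the sets $A,B$ are $\sigma$-tame and there are tame compacta $P_j\subset U_j$ with $|B\cap P_j|=\kappa$. Replace $P_j$ by the closed set of points all of whose neighborhoods contain $\kappa$ points of $B\cap P_j$. Then the spaces $B\cap P_j$ are $\kappa$-crowded, and hence homeomorphic. By Lavrentiev's theorem \cite[3.9]{Ke}, a homeomorphism $B\cap P_0\to B\cap P_j$ extends to a homeomorphism $\varphi_j$ of a $G_\delta$-set $G_j\subset P_0$ onto a subset of $P_j$. As $\varphi_j$ is injective, it is $(B,B)$-exact. By Proposition~\ref{p:weak}(2), the Polish space $\bigcap_jG_j$ contains a compact set $D$ with $|B\cap D|=\kappa$.

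Choose embeddings $i_n:D\to C_n$ for $n\ge1$. Let $K$ be any tame compactum in $X$, and choose an embedding $i_0:K\to C_0$. The sets
$$B'=\bigcup_{n\ge1}i_n(B\cap D)\quad\mbox{and}\quad A'=i_0(A\cap K)\cup B'$$
are $\kappa$-dense in $Y$, so $h(A')=B'$ for some homeomorphism $h$ of $Y$. The tame compacta
$$K_n=\{x\in K:h(i_0(x))\in i_n(D)\},\quad n\ge1,$$
cover $A\cap K$. For $x\in K_n$ we have
$$x\in A\iff i_0(x)\in A'\iff h(i_0(x))\in B'\iff i_n^{-1}(h(i_0(x)))\in B.$$
Therefore, for every $j$, the map $\varphi_j\circ i_n^{-1}\circ h\circ i_0$ is an $(A,B)$-exact embedding of $K_n$ into the tame compactum $P_j\subset U_j$. Since countably many such sets $K$ cover $A$, the set $B$ absorbs $A$.
\end{proof}

Thus, for such $\kappa$, the statements $\BA_\kappa(2^\w)$, $\BA_\kappa(\II^\w)$ and $\BA_\kappa(\IR^n)$, $n\ge2$, are all equivalent, and they follow from $\BA_\kappa(\IR)$. Two questions about larger cardinals are not answered by our arguments.

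\begin{problem}
Is it consistent that $\BA_\kappa(\IR^2)$ holds for some $\kappa$ with $\qq<\kappa<\cc$? In particular, if $\cc>\w_2$, does $\BA_{\w_2}(\IR^2)$ imply $\BA_{\w_1}(\IR^2)$?
\end{problem}

\begin{problem}
Does $\BA^-_\kappa$ imply $\BA_\kappa(\IR^2)$ for every uncountable $\kappa<\cc$?
\end{problem}

\end{document}
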